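\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Gc}{\mathcal G}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ta}{\mathfrak a}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}

\title[Non-Gaussian LDP for water waves]{Non-Gaussian large deviations principle for deep water gravity waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

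\begin{document}

\begin{abstract}
We prove a large deviations principle for the crest height in the full two-dimensional deep water wave equations with narrow-band Gaussian initial data. On the Benjamin--Feir timescale, the rate function is given by an optimization problem for the focusing NLS equation. It drops below the Gaussian rate immediately. At long times it grows only linearly in the height, with an explicit constant, and the highest crests are produced by the modulational instability of an almost uniform wave train.
\end{abstract}

\maketitle

\section{Introduction}

In the linear theory of ocean waves the sea surface is a Gaussian field, and the probability of a crest of height $H$ decays like $\exp(-cH^2)$. A high crest then appears when many independent waves happen to be in phase, a mechanism known as dispersive focusing. A competing explanation of rogue waves is nonlinear focusing. A uniform wave train on deep water is unstable to modulations \cite{BF,Zak}, and the instability can gather its energy into a short group. Simulations and formal theory predict that this effect makes high crests much more frequent when the spectrum is narrow \cite{OOSB,Jan}.

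Dematteis, Grafke, Onorato and Vanden-Eijnden \cite{DGV,DGOV} made this prediction quantitative. They replace the fluid by an envelope equation of NLS type and minimize the Gaussian cost among all initial envelopes that reach a given height. The minimizers, called instantons, were computed numerically and agree with the extreme waves measured in a wave tank.

For the equations of the fluid, the known large deviations principle (LDP) supports the linear picture. Berti, Grande, Maspero and Staffilani \cite{BGMS} proved that, for a fixed spectrum and small amplitudes, the Gaussian rate persists for very long times and is realized by dispersive focusing. To our knowledge, it was not known whether nonlinear focusing can dominate the statistics of extreme crests for the water wave equations themselves.

In this paper we show that it does in a narrow-band sea. We prove the instanton formula for the full equations, and we determine its behavior for large heights. The tail turns out to be exponential rather than Gaussian.

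\subsection{Statement of results}

We consider irrotational gravity waves on infinitely deep water, with $x\in\T=\R/2\pi\Z$:
\begin{equation}\label{eq:ww}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-\eta-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}.
\end{equation}
Here $\eta$ is the elevation, $\psi$ is the velocity potential at the surface, and $G(\eta)$ is the Dirichlet--Neumann operator.

Let $N$ be a large integer, the carrier wavenumber. Our units of height and time are
\[
h_N=\frac{1}{\sqrt2\,N^2},\qquad t_N=8N^{3/2}.
\]
To an envelope $v=\sum_j v_je^{ijx}$ we associate the following superposition of linear waves traveling to the right:
\begin{equation}\label{eq:data}
\eta_0=h_N\sum_{|j|<N}\im\big(v_je^{-i(N-j)x}\big),\qquad
\psi_0=h_N\sum_{|j|<N}\frac{\re\big(v_je^{-i(N-j)x}\big)}{\sqrt{N-j}}.
\end{equation}
The random sea is given by \eqref{eq:data} with
\begin{equation}\label{eq:V}
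v=V=\eps\sum_{j\in\Z}c_j\,g_j\,e^{ijx}.
\end{equation}
The $g_j$ are independent standard complex Gaussians, $\mathbb E|g_j|^2=1$. The $c_j$ are fixed positive numbers that decay faster than any power of $|j|$. We set
\[
\sigma^2=\sum_j c_j^2,\qquad c_*=\max_j c_j,\qquad
\Delta^2=\frac1{\sigma^2}\sum_j j^2c_j^2-\Big(\frac1{\sigma^2}\sum_j jc_j^2\Big)^2>0 .
\]

For a nonempty compact set $\Theta\subset[0,\infty)$, the highest crest at the times $t_N\Theta$ is
\[
\Cc(\Theta)=h_N^{-1}\max_{\tau\in\Theta}\,\max_{x\in\T}\,\eta(\tau t_N,x).
\]
If the smooth solution does not exist up to time $t_N\max\Theta$, we may give $\Cc(\Theta)$ any value, because this event will be shown to be negligible.

Let $S_\tau$ be the flow of the focusing NLS equation
\begin{equation}\label{eq:nls}
i\pa_\tau u+\pa_x^2u+2|u|^2u=0,\qquad x\in\T,
\end{equation}
and define
\begin{equation}\label{eq:rate}
I_\tau(z)=\min\big\{\norm{v}_\Hc^2\ \big|\ \norm{S_\tau v}_{L^\infty}\ge z\big\},\qquad
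\norm{v}_\Hc^2=\sum_j\frac{|v_j|^2}{c_j^2}.
\end{equation}
By the Cauchy--Schwarz inequality, $I_0(z)=z^2/\sigma^2$. The linear flow preserves the law of the data, so this is the rate predicted by linear theory at every time.

\begin{thm}\label{thm:main}
Let $\eta$ solve \eqref{eq:ww} with the random data \eqref{eq:data}--\eqref{eq:V}. For every $z>0$ and every nonempty compact $\Theta\subset[0,\infty)$,
\begin{equation}\label{eq:ldp}
\lim_{\eps\to0,\ N\to\infty}\eps^2\log\Prob\big(\Cc(\Theta)\ge z\big)=-\min_{\tau\in\Theta}I_\tau(z),
\end{equation}
where no relation between $\eps$ and $N$ is required. For each $z>0$, the rate function satisfies
\begin{equation}\label{eq:short}
I_\tau(z)=\frac{z^2}{\sigma^2}\big(1-4\Delta^2z^2\tau^2+O_z(\tau^3)\big)\qquad\text{as }\tau\to0 .
\end{equation}
For large heights it grows linearly:
\begin{equation}\label{eq:long}
\lim_{z\to\infty}\frac1z\,\inf_{\tau\ge0}I_\tau(z)=\lim_{z\to\infty}\frac1z\,\limsup_{\tau\to\infty}I_\tau(z)=\frac1{\pi c_*^2}.
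\end{equation}
\end{thm}

Our second result describes the seas that produce these crests.

\begin{thm}\label{thm:mechanism}
Condition on the event $\Cc(\{\tau\})\ge z$, and let $\eps\to0$, $N\to\infty$.
\begin{enumerate}
\item[(i)] The distance in $H^{10}(\T)$ from $V$ to the set of minimizers of \eqref{eq:rate} tends to zero in probability.
\item[(ii)] Suppose that $c_j=c_*$ for a single index $j=j_*$, and let $\theta>0$. If $z\ge z_0(\theta)$ and $\tau\ge\tau_0(z,\theta)$, then with conditional probability tending to one,
\[
\Big|\,|V_{j_*}|-\sqrt{z/\pi}\,\Big|+\sum_{j\ne j_*}|V_j|\le\theta\sqrt z .
\]
\end{enumerate}
\end{thm}

\begin{rk}
Take $\Theta=[0,\tau]$ with $\tau>0$. By \eqref{eq:short}, crests of every height $z$ are exponentially more likely than linear theory predicts. By \eqref{eq:long}, the Gaussian tail $\exp(-z^2/\eps^2\sigma^2)$ is replaced, for large $z$ and $\tau$, by
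\[
\exp\Big(-(1+o(1))\,\frac{z}{\pi c_*^2\eps^2}\Big).
\]
The constant depends on the peak of the spectrum and not on its total variance. The data in Theorem \ref{thm:mechanism}(ii) have $\sum_j|V_j|\lesssim\sqrt z$, so no arrangement of their phases could produce a crest of height $z$ by linear superposition.
\end{rk}

\begin{rk}
The typical steepness of the sea is of order $\eps/N$, and its relative bandwidth is of order $1/N$. Thus $\eps$ is proportional to the Benjamin--Feir index of \cite{Jan}. Since \eqref{eq:ldp} is a joint limit, it also holds up to an arbitrarily small error for a fixed small index and all large $N$. The rogue waves have steepness of order $z/N\to0$, so the effect is not due to the sharpening of crests by bound harmonics.
\end{rk}

\begin{rk}
The parameters $z$ and $\tau$ are fixed in \eqref{eq:ldp}, and the limits in \eqref{eq:long} are taken afterwards. We make no claim about crests whose steepness is of order one.
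\end{rk}

\subsection{Some background literature}

Garrido, Grande, Kurianski and Staffilani \cite{GGKS} proved an LDP with the Gaussian rate for the weakly nonlinear cubic NLS equation. It was extended to rougher data in \cite{LW,FY}, and there are analogues for KdV \cite{BG} and for water waves \cite{BGMS}. There is no conflict between \cite{BGMS} and Theorem \ref{thm:main}. In that work the spectrum is fixed, whereas ours moves to high wavenumbers with a fixed width.

Rates below the Gaussian one have been obtained for semilinear equations. Grande \cite{Gr} treated the beating NLS equation with two random modes, where resonant energy exchange lowers the rate but leaves it quadratic in $z$. That paper bounds the supremum by the conserved mass, and matches the bound with data concentrated on the mode of largest variance. We use the same two-sided argument for \eqref{eq:long}. Xu and Li \cite{XL} used an Akhmediev breather to show that the Gaussian rate can fail for the cubic NLS equation with quasi-periodic data.

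The NLS approximation of \eqref{eq:ww} was derived by Zakharov \cite{Zak}. It was justified on the line by Totz and Wu \cite{TW} and by Ifrim and Tataru \cite{IT}, and for periodic perturbations of Stokes waves by Chen and Su \cite{CS}. We need it for arbitrary periodic envelopes and for the unprepared data \eqref{eq:data}. Our proof follows the scheme of \cite{IT} and relies on the energy estimates of Hunter, Ifrim and Tataru \cite{HIT}.

On the NLS side, we use higher-order Akhmediev breathers \cite{AK}, whose peak height was computed in \cite{CANB}. Our amplitude bound in terms of the mass is a counterpart of the spectral bounds for finite-gap solutions in \cite{BT,Wr}.

\subsection{Strategy of proof}

The proof has three ingredients.

\subsubsection{Approximation of the dynamics}
Uniformly for $v$ in a ball of $H^{10}$, the solution of \eqref{eq:ww} exists up to time $\tau t_N$, and its envelope is $S_\tau v+O(N^{-1/4})$. Since the ball can be arbitrarily large, this gives \eqref{eq:ldp}.

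\subsubsection{A sharp bound in terms of the mass}
For large smooth data of mass $M=\int_\T|v|^2$, we show that $\sup_\tau\norm{S_\tau v}_{L^\infty}$ is at most $M/2$, up to a term of lower order. The proof applies Bernstein's inequality to an entire function built from the monodromy matrix. Since $M/2\le\pi c_*^2\norm v_\Hc^2$, reaching the height $z$ costs asymptotically at least $z/(\pi c_*^2)$.

\subsubsection{Focusing of a plane wave}
A plane wave of amplitude $\rho$ has about $2\rho$ unstable modes. If all of them peak at the same point and time, the amplitude reaches $\pi\rho^2+O(\rho)$, which is half of the mass to leading order. Given enough time, the perturbation that triggers this has negligible cost. The plane wave $\rho e^{ij_*x}$ therefore saturates both inequalities above.

\subsection{Outline}
Section \ref{sec:approx} contains the approximation of the water wave dynamics, and Section \ref{sec:ldp} the LDP. In Section \ref{sec:amplitude} we find the largest amplitude that an NLS solution can reach. In Section \ref{sec:rate} we derive the asymptotics of the rate function.

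\subsection{Notation}
We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$, where $C$ may depend on the sequence $(c_j)$ and on the parameters indicated, but never on $\eps$ or $N$. The space $\Hc$ is the Hilbert space with the norm in \eqref{eq:rate}. It contains the trigonometric polynomials and embeds compactly in every $H^s(\T)$. We use without comment that \eqref{eq:nls} is globally well-posed in $H^s(\T)$ for integers $s\ge1$, with a smooth flow that is bounded on bounded sets for bounded times \cite{Bou}.

\section{Holomorphic coordinates and approximate dynamics}\label{sec:approx}

The goal of this section is the following deterministic statement.

\begin{prop}\label{prop:approx}
Let $K,\tau_0>0$. There exist $N_0$ and $C$ such that the following holds for $N\ge N_0$ and $\norm v_{H^{10}}\le K$. The solution of \eqref{eq:ww}--\eqref{eq:data} exists and is smooth on $[0,\tau_0t_N]$, and for $t=\tau t_N$ with $\tau\in[0,\tau_0]$,
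\[
\sup_{x\in\T}\Big|h_N^{-1}\eta(t,x)-\im\Big(e^{-i(Nx-\sqrt N t)}\,(S_\tau v)\big(x-\tfrac{t}{2\sqrt N}\big)\Big)\Big|\le CN^{-1/4}.
\]
\end{prop}

In this section, implicit constants may depend on $K$ and $\tau_0$, and $\delta=1/N$ is small.

\subsection{The equations}

We replace $(\eta,\psi)$ by $(N\eta,N^{3/2}\psi)(t/\sqrt N,x/N)$, which also solves \eqref{eq:ww}. The period becomes $2\pi N$, the carrier wavenumber becomes $1$, and the time interval becomes $[0,8\tau_0\delta^{-2}]$.

For $f=\sum_{\xi\in\delta\Z}f_\xi e^{i\xi\al}$, let $\av f=f_0$ be its mean and set
\[
|f|_k=\sum_\xi(1+|\xi|)^k|f_\xi|,\qquad \norm f_k^2=\sum_\xi(1+|\xi|)^{2k}|f_\xi|^2 .
\]
For $k\ge0$ we have, uniformly in $\delta$,
\begin{equation}\label{eq:norms}
\begin{gathered}
|fg|_k\le|f|_k|g|_k,\qquad \norm{fg}_{\pm k}\le|f|_k\norm g_{\pm k},\\
\norm{fg}_k\lesssim|f|_0\norm g_k+\norm f_k|g|_0,\qquad
\norm f_k\le|f|_k\lesssim\delta^{-1/2}\norm f_{k+1}.
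\end{gathered}
\end{equation}
We call $f$ holomorphic if $f_\xi=0$ for $\xi>0$, and we put $Pf=\frac12f_0+\sum_{\xi<0}f_\xi e^{i\xi\al}$.

As in \cite{HIT}, we parametrize the surface conformally by $Z=\al+W(t,\al)$. Here $W$ is holomorphic with $\re\av W=0$. The complex potential $Q$ is holomorphic and is defined modulo constants. Thus $\eta(t,\re Z)=\im W$ and $\psi(t,\re Z)=\re Q$. Set
\[
J=|Z_\al|^2,\qquad R=\frac{Q_\al}{Z_\al},\qquad Y=\frac{W_\al}{Z_\al},\qquad
F=P\Big[\frac{Q_\al-\bar Q_\al}{J}\Big].
\]
As long as $|W_\al|_0<1$, the system \eqref{eq:ww} is equivalent to
\begin{equation}\label{eq:hol}
W_t+FZ_\al=0,\qquad Q_t+FQ_\al-iW+P|R|^2=0,
\end{equation}
where the second equation holds modulo constants. We have $F=R+\Gamma$ with $\Gamma=P[\bar RY-R\bar Y]$, so \eqref{eq:hol} can be written as
\begin{equation}\label{eq:hol2}
W_t+Q_\al+Z_\al\Gamma=0,\qquad Q_t-iW+RQ_\al+\Gamma Q_\al+P|R|^2=0.
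\end{equation}
For $U=(W,Q)$ we write $|U|_k=|W|_k+|Q_\al|_k$ and $\norm U_k=\norm W_k+\norm{Q_\al}_k$.

We use the following results of \cite{HIT}, which treats both the line and the circle. See Theorem 1, Section 3 and Appendix A there. Part (ii) is restated in this form in \cite[Theorem 1]{AIT}.

\begin{thm}[\cite{HIT}]\label{thm:HIT}
Let
\[
\mathsf A=\norm{W_\al}_{L^\infty}+\norm Y_{L^\infty}+\norm{|D|^{1/2}R}_{L^\infty\cap B^0_{\infty,2}},\qquad
\mathsf B=\norm{|D|^{1/2}W_\al}_{BMO}+\norm{R_\al}_{BMO}.
\]
\begin{enumerate}
\item[(i)] For every $n\ge1$, the system satisfied by $(W_\al,R)$ is locally well-posed in $H^n\times H^{n+1/2}$ for data with $|Z_\al|$ bounded below. The solution can be continued as long as $\mathsf A$ and $\mathsf B$ stay bounded.
\item[(ii)] For every $n\ge1$ there is an energy $E_n$ such that, as long as $\mathsf A$ is small,
\[
E_n\approx\norm{\pa_\al^nW_\al}_{L^2}^2+\norm{\pa_\al^nR}_{\dot H^{1/2}}^2,\qquad \frac{d}{dt}E_n\le C_n\,\mathsf A\mathsf B\,E_n .
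\]
\end{enumerate}
\end{thm}

Statement (ii) is invariant under the scaling of \eqref{eq:ww}, so its constants do not depend on the period. When $|U|_2$ is small, $\mathsf A+\mathsf B\lesssim|U|_2$. The pair $(W,Q)$ is recovered from $(W_\al,R)$ by integrating \eqref{eq:hol} in time. We also use the standard consequence of the local theory that smooth solutions depend differentiably on parameters in the data.

\subsection{The linearized equation}

The next lemma is a version of the cubic estimate in \cite[Section 2]{HIT}, and it uses the cubic correction to the energy found there. We give a direct proof that keeps track of the zero modes.

\begin{lem}\label{lem:lin}
Let $U^s$ be a smooth family of solutions of \eqref{eq:hol} on $[t_0,t_1]$. Fix $s$, and suppose that $t_1-t_0\lesssim\delta^{-2}$ and that $|U^s(t)|_6\lesssim\delta$ on $[t_0,t_1]$. Then $(w,q)=\pa_sU^s$ satisfies
\[
\norm{w(t)}_0+\norm{q_\al(t)}_{-1}\lesssim\norm{w(t_0)}_1+\norm{q(t_0)}_1,\qquad t\in[t_0,t_1].
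\]
\end{lem}

\begin{proof}
\textbf{Step 1. A real system.}
The function $b=F+\bar Q_\al/J$ is real, and $Z_t+bZ_\al=\bar R$. Thus $D_t=\pa_t+b\pa_\al$ is the material derivative. The pressure gradient is normal to the surface, so Euler's equation reads
\begin{equation}\label{eq:taylor}
D_tR-i=-i\ta\bar Z_\al
\end{equation}
with a real function $\ta$. From \eqref{eq:hol} we obtain
\begin{equation}\label{eq:bc}
\im(Z_t\bar Z_\al)=-\im Q_\al,\qquad \re(Q_t-RZ_t)+\tfrac12|R|^2+\im W=\text{const}.
\end{equation}
Here and below, ``const'' means independent of $\al$.

Set $r=q-Rw$, $m=\im(w\bar Z_\al)$ and $\varphi=\re r$. We differentiate the first identity in \eqref{eq:bc} with respect to $s$ and use $\bar Z_t=R-b\bar Z_\al$. This gives
\[
m_t=-\im q_\al+\pa_\al\im(w\bar Z_t)=-\im r_\al-(bm)_\al .
\]
Next we differentiate the second identity, using $\pa_sR=(r_\al+R_\al w)/Z_\al$ and $\bar R-Z_t=bZ_\al$. This gives $D_t\varphi+\re\big(w(D_tR-i)\big)=\text{const}$. Since $r$ is holomorphic, $-\im r_\al=|D|\varphi$. By \eqref{eq:taylor} we arrive at
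\begin{equation}\label{eq:lin}
m_t+(bm)_\al=|D|\varphi,\qquad \varphi_t+b\varphi_\al+\ta m=\text{const}.
\end{equation}

Expanding $1/Z_\al$ in a geometric series and using \eqref{eq:norms} and \eqref{eq:hol2}, we find
\begin{equation}\label{eq:exp1}
|W_{\al t}+Q_{\al\al}|_4+|Q_{\al t}-iW_\al|_4+|b-2\re Q_\al|_4\lesssim\delta^2 .
\end{equation}
In the same way, $\ta=(1+iD_tR)/\bar Z_\al$ satisfies
\begin{equation}\label{eq:exp2}
|\ta-1+2\re W_\al|_1+|\ta_t-2\re Q_{\al\al}|_0\lesssim\delta^2 .
\end{equation}

\textbf{Step 2. The quadratic energy.}
Let $\mathcal E_0=\av{\ta m^2+\varphi|D|\varphi}$ and $\mu=2iPm$. Then $\norm\mu_0+\norm{r_\al}_{-1}\lesssim\mathcal E_0^{1/2}$. By \eqref{eq:lin} and the identity $-2\varphi_\al|D|\varphi=\im(r_\al^2)$,
\[
\frac{d}{dt}\mathcal E_0=\av{(\ta_t+b\ta_\al-\ta b_\al)m^2}+\im\av{b\,r_\al^2}.
\]
The coefficient of $m^2$ is $O(\delta^2)$ by \eqref{eq:exp1}--\eqref{eq:exp2}.

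If $f_1,f_2$ are holomorphic, their frequencies have the same sign and so satisfy $|\xi_1|,|\xi_2|\le|\xi_1+\xi_2|$. Hence, for any function $f$,
\begin{equation}\label{eq:tri}
|\av{ff_1f_2}|\le|f|_4\norm{f_1}_{-2}\norm{f_2}_{-2}.
\end{equation}
Since $\av{Q_\al r_\al^2}=0$, it follows that
\begin{equation}\label{eq:E0}
\frac{d}{dt}\mathcal E_0=\im\av{\bar Q_\al r_\al^2}+O(\delta^2\mathcal E_0).
\end{equation}

\textbf{Step 3. The cubic correction.}
Let
\[
\mathcal E_1=\im\av{\bar Q_\al\mu r_\al}-\tfrac12\re\av{\bar W_\al\mu^2}.
\]
By \eqref{eq:tri}, $\mathcal E_1=O(\delta\mathcal E_0)$. From \eqref{eq:lin},
\[
\mu_t=-r_\al-2iP(bm)_\al,\qquad r_{\al t}=i\mu_\al-2P\big((\ta-1)m+b\varphi_\al\big)_\al .
\]
The two terms containing $P$ are holomorphic, and they are $O(\delta\mathcal E_0^{1/2})$ in the norm $\norm\cdot_{-2}$. Using \eqref{eq:exp1} and \eqref{eq:tri}, we obtain, up to errors $O(\delta^2\mathcal E_0)$,
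\begin{align*}
\frac d{dt}\im\av{\bar Q_\al\mu r_\al}&=-\re\av{\bar W_\al\mu r_\al}-\im\av{\bar Q_\al r_\al^2}+\re\av{\bar Q_\al\mu\mu_\al},\\
\frac d{dt}\tfrac12\re\av{\bar W_\al\mu^2}&=-\re\av{\bar W_\al\mu r_\al}+\re\av{\bar Q_\al\mu\mu_\al}.
\end{align*}
Together with \eqref{eq:E0}, this gives $\frac d{dt}(\mathcal E_0+\mathcal E_1)=O(\delta^2\mathcal E_0)$. By Gronwall's inequality,
\[
\mathcal E_0(t)^{1/2}\lesssim\mathcal E_0(t_0)^{1/2}\lesssim\norm{w(t_0)}_1+\norm{q(t_0)}_1 .
\]

Finally, $w/Z_\al$ is holomorphic with imaginary part $m/J$, and its mean $\av w$ is purely imaginary. Therefore $w=2iZ_\al P[m/J]$, and $\norm w_0\lesssim\mathcal E_0^{1/2}$. The bound for $q_\al=r_\al+(Rw)_\al$ follows.
\end{proof}

\subsection{The approximate solution}

Let
\[
E=e^{-i(\al-t)},\qquad X=\delta(\al-t/2),\qquad T=\delta^2t .
\]
Let $A(T,X)$ be the function $2^{-1/2}(S_{T/8}v)(X)$ with its Fourier series truncated to $|j|\le N/10$. It is bounded in $H^{10}(\T)$ for $T\le8\tau_0$. By \eqref{eq:nls},
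\[
\mathcal N:=A_T-\tfrac i8A_{XX}-\tfrac i2|A|^2A
\]
comes only from the truncation, and it is $O(\delta)$ in $H^2(\T)$. With $p=P|A|^2$, we define $U^a=(W^a,Q^a)$ by
\begin{align*}
W^a&=\delta AE-i\delta^2\big(p+A^2E^2\big)+\delta^3\Big(\tfrac12p_X+iP\im(\bar AA_X)+AA_XE^2-\tfrac32A^3E^3\Big),\\
Q^a&=\delta AE-i\delta^2\big(p+\tfrac12A_XE+A^2E^2\big)+\delta^3\Big(\big(\tfrac12|A|^2A-\tfrac38A_{XX}\big)E+\tfrac12AA_XE^2-\tfrac32A^3E^3\Big).
\end{align*}
Both functions have frequencies in $[-4,0]$, and $\re\av{W^a}=0$. Hence, for every $k$,
\begin{equation}\label{eq:Ua}
|W^a-\delta AE|_k+|Q^a-\delta AE|_k\lesssim_k\delta^2,\qquad |U^a|_k\lesssim_k\delta .
\end{equation}

\begin{lem}\label{lem:residual}
For $U=U^a$, the left-hand sides of \eqref{eq:hol2} are $O(\delta^4)$ in the norm $|\cdot|_1$.
\end{lem}

\begin{proof}
On a term $f(T,X)E^k$, the derivative $\pa_\al$ acts as $-ik+\delta\pa_X$, and $\pa_t$ acts as $ik-\frac\delta2\pa_X+\delta^2\pa_T$. Suppose that $f$ is a product of at most three factors $A$, $\bar A$ or their derivatives. Because of the truncation, $P$ then keeps $fE^k$ if $k\ge1$ and removes it if $k\le-1$.

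Up to $O(\delta^3)$, we have
\begin{align*}
Y&=-i\delta AE+\delta^2(A_XE-A^2E^2),\\
R&=-i\delta AE+\delta^2(\tfrac12A_XE-A^2E^2),\\
Q_\al&=-i\delta AE+\delta^2(\tfrac12A_XE-2A^2E^2).
\end{align*}
We write $\Gamma=P[\overline{(R-Y)}\,Y-(R-Y)\bar Y]$. Up to $O(\delta^4)$, the nonlinear terms are then
\begin{align*}
\Gamma&=\tfrac i2\delta^3p_X,\\
RQ_\al&=-\delta^2A^2E^2+\delta^3\big(-iAA_XE^2+3iA^3E^3\big),\\
P|R|^2&=\delta^2p-\delta^3\big(P\im(\bar AA_X)+i|A|^2AE\big).
\end{align*}
Up to $O(\delta^4)$, the linear terms are
\begin{align*}
W_t+Q_\al&=\delta^3\big(\mathcal NE-\tfrac i2p_X\big),\\
Q_t-iW&=\delta^2(A^2E^2-p)+\delta^3\Big(P\im(\bar AA_X)+(\mathcal N+i|A|^2A)E+iAA_XE^2-3iA^3E^3\Big).
\end{align*}
Both left-hand sides of \eqref{eq:hol2} therefore equal $\delta^3\mathcal NE+O(\delta^4)$. The remainders involve at most four derivatives of $A$ and two derivatives of $A_T$, so they are bounded in $|\cdot|_1$ by \eqref{eq:norms}.
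\end{proof}

\begin{lem}\label{lem:data}
The holomorphic coordinates $U_0=(W_0,Q_0)$ of the rescaled data \eqref{eq:data} are smooth, and
\[
|W_0-W^a(0)|_{40}+|Q_0-Q^a(0)|_{40}\lesssim\delta^2 .
\]
\end{lem}

\begin{proof}
The rescaled data have frequencies in $(-2,2)$. We have $|(1-j\delta)^{-1/2}-1|\lesssim\delta j^2$ for $|j|<N$, and $\sum_{|j|>N/10}|v_j|\lesssim\delta$. Therefore, at $t=0$,
\[
|2iP\eta_0-\delta AE|_{40}+|2P\psi_0-\delta AE|_{40}\lesssim\delta^2 .
\]
We look for $W_0=2iPy$, where $y$ is real and solves
\[
y=\eta_0\big(\al+\re(2iPy)\big).
\]
We expand $\eta_0(\al+f)=\sum_n\eta_0^{(n)}f^n/n!$ and use $|\eta_0^{(n)}|_{40}\lesssim2^n\delta$. This shows that the right-hand side is a contraction on a ball $|y|_{40}\le C\delta$, and that the solution satisfies $|y-\eta_0|_{40}\lesssim\delta^2$. It is smooth, as one sees by differentiating the equation.

Since $|\pa_\al W_0|_0<1$, the map $\al+W_0$ is conformal from the lower half-plane onto the fluid domain. The same expansion shows that $Q_0=2P[\psi_0(\al+\re W_0)]$ satisfies $|Q_0-2P\psi_0|_{40}\lesssim\delta^2$. We conclude by \eqref{eq:Ua}.
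\end{proof}

\subsection{Comparison with the exact solution}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
As in \cite{IT}, we connect the approximate solution to the true one by a family of exact solutions. Let $t_{\max}=8\tau_0\delta^{-2}$. For $s\in[-1,t_{\max}]$, let $U^s$ be the solution of \eqref{eq:hol} that starts at time $s_+=\max(s,0)$ from
\[
U^s(0)=U^a(0)+|s|\,\big(U_0-U^a(0)\big)\quad\text{if }s\le0,\qquad U^s(s)=U^a(s)\quad\text{if }s\ge0 .
\]
The solution that we want is $U^{-1}$. Let $t_*$ be the supremum of the times $t_1\le t_{\max}$ such that, for all $s\in[-1,t_1]$, the solution $U^s$ exists on $[s_+,t_1]$ and satisfies
\begin{equation}\label{eq:boot}
|U^s(t)-U^a(t)|_6\le\delta .
\end{equation}
By Lemma \ref{lem:data} and the local theory, $t_*>0$. We now improve \eqref{eq:boot} for $t<t_*$.

\textbf{Step 1. High norms.}
By \eqref{eq:Ua} and \eqref{eq:boot}, $|U^s|_6\lesssim\delta$, so $\mathsf A\mathsf B\lesssim\delta^2$. All the initial data are $O(\delta)$ in $|\cdot|_{39}$. Theorem \ref{thm:HIT}(ii) with $n=31$ and Gronwall's inequality bound the top derivatives of $W_\al$ and $R$. Together with $|U^s|_6\lesssim\delta$, this gives $\norm{W^s_\al}_{31}+\norm{R^s}_{31}\lesssim\delta$. Since $Q_\al=RZ_\al$, we obtain from \eqref{eq:norms}
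\begin{equation}\label{eq:high}
\norm{U^s(t)}_{31}\lesssim\delta .
\end{equation}

\textbf{Step 2. Low norms.}
For $s<0$, the derivative $\pa_sU^s$ at time $0$ equals $U^a(0)-U_0$, which is $O(\delta^2)$ by Lemma \ref{lem:data}. For $s>0$, we differentiate the identity $U^s(s)=U^a(s)$. This shows that $\pa_sU^s$ at time $s$ equals the residual of $U^a$, which is $O(\delta^4)$ by Lemma \ref{lem:residual}. We apply Lemma \ref{lem:lin} and use $U^t(t)=U^a(t)$ to get
\begin{equation}\label{eq:low}
\norm{U^s(t)-U^a(t)}_{-1}\le\int_s^t\norm{\pa_{s'}U^{s'}(t)}_{-1}\,ds'\lesssim\delta^2+t_{\max}\,\delta^4\lesssim\delta^2 .
\end{equation}

\textbf{Step 3. Conclusion.}
Interpolation between \eqref{eq:high} and \eqref{eq:low} gives $\norm{U^s-U^a}_7\lesssim\delta^{7/4}$. By \eqref{eq:norms},
\begin{equation}\label{eq:improved}
|U^s(t)-U^a(t)|_6\lesssim\delta^{5/4}.
\end{equation}
This improves \eqref{eq:boot} for small $\delta$. By \eqref{eq:high} and Theorem \ref{thm:HIT}(i), all the solutions extend beyond $t_*$ by a time independent of $s$. If $t_*<t_{\max}$, then \eqref{eq:boot} would persist beyond $t_*$ by continuity, which is impossible. Hence $t_*=t_{\max}$.

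Take $s=-1$. The surface is a graph, because $|W_\al|_0\lesssim\delta$. By \eqref{eq:Ua} and \eqref{eq:improved},
\[
\eta(t,\al+\re W)=\delta\im(AE)+O(\delta^{5/4}).
\]
We have $\re W=O(\delta)$, and $AE$ is Lipschitz in $\al$ with constant $O(1)$. So we may replace $\al+\re W$ by $\al$ on the left. Removing the truncation in $A$ costs $O(\delta^2)$. Undoing the scaling gives the result.
\end{proof}

\section{Large deviations principle}\label{sec:ldp}

Fix $\Theta$ and let
\[
\Gc(v)=\max_{\tau\in\Theta}\norm{S_\tau v}_{L^\infty},\qquad I(z)=\inf\{\norm v_\Hc^2\mid\Gc(v)\ge z\}.
\]
The functional $\Gc$ is continuous on $H^{10}$, and $I(z)=\inf_{\tau\in\Theta}I_\tau(z)$.

\begin{lem}\label{lem:cont}
The infimum defining $I(z)$ is finite and attained, and $I$ is continuous on $(0,\infty)$.
\end{lem}

\begin{proof}
The constant function $v=z$ is admissible, so $I(z)<\infty$. Closed balls of $\Hc$ are compact in $H^{10}$. This gives the existence of minimizers and the left continuity of the nondecreasing function $I$.

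For right continuity, let $v$ be a minimizer, and choose $\tau\in\Theta$ and $x$ with $|S_\tau v(x)|\ge z$. The derivative $DS_\tau(v)$ is invertible on $H^{10}$. Thus the bounded real-linear functional
\[
f\longmapsto\re\big(\overline{S_\tau v(x)}\,(DS_\tau(v)f)(x)\big)
\]
is not zero, and it is positive on some trigonometric polynomial $f$. Then $\Gc(v+\kappa f)>z$ for small $\kappa>0$, while $\norm{v+\kappa f}_\Hc\to\norm v_\Hc$ as $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:ldp}]
We use the LDP for Gaussian measures \cite[Section 4.9]{Bog}. For closed $\mathcal F$ and open $\mathcal O$ in $H^{10}$, it states that
\begin{equation}\label{eq:gauss}
\limsup_{\eps\to0}\eps^2\log\Prob(V\in\mathcal F)\le-\inf_{\mathcal F}\norm\cdot_\Hc^2,\qquad
\liminf_{\eps\to0}\eps^2\log\Prob(V\in\mathcal O)\ge-\inf_{\mathcal O}\norm\cdot_\Hc^2 .
\end{equation}
Fix $\theta\in(0,z)$. Choose $K$ so large that $\norm v_\Hc^2\ge I(2z+\theta)+1$ on the closed set $\mathcal B=\{\norm v_{H^{10}}\ge K\}$.

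Outside $\mathcal B$, Proposition \ref{prop:approx} applies, and in particular the solution exists. On any interval of length $2\pi/N$, the carrier takes every phase, while the envelope varies by $O(1/N)$. Hence $|\Cc(\Theta)-\Gc(V)|\le\theta/2$ outside $\mathcal B$ for all large $N$, independently of $\eps$. It follows that
\[
\Prob\big(\Gc(V)>z+\tfrac\theta2\big)-\Prob(V\in\mathcal B)\le\Prob\big(\Cc(\Theta)\ge z\big)\le\Prob\big(\Gc(V)\ge z-\theta\big)+\Prob(V\in\mathcal B).
\]
By \eqref{eq:gauss}, the event $V\in\mathcal B$ is negligible on both sides. Every limit point of $\eps^2\log\Prob(\Cc(\Theta)\ge z)$ therefore lies in $[-I(z+\theta),-I(z-\theta)]$. We let $\theta\to0$ and apply Lemma \ref{lem:cont}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mechanism}(i)]
Take $\Theta=\{\tau\}$, and let $\mathcal O$ be an open neighborhood of the set of minimizers. For small $\theta>0$, the infimum of $\norm\cdot_\Hc^2$ on the closed set $\{\Gc\ge z-\theta\}\setminus\mathcal O$ is larger than $I(z)$. Otherwise compactness would produce a minimizer outside $\mathcal O$. The upper bound in the previous proof now shows that $\Prob(V\notin\mathcal O,\ \Cc(\Theta)\ge z)$ is exponentially smaller than $\Prob(\Cc(\Theta)\ge z)$.
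\end{proof}

\section{Analysis of the maximal amplitude}\label{sec:amplitude}

Equation \eqref{eq:nls} is the compatibility condition of the Lax pair \cite{ZS}
\begin{equation}\label{eq:lax}
\Psi_x=(-i\lambda\sigma_3+\mathbf U)\Psi,\qquad
\Psi_\tau=\big(-2i\lambda^2\sigma_3+2\lambda\mathbf U+i\sigma_3(\mathbf U_x-\mathbf U^2)\big)\Psi,
\end{equation}
where
\[
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \mathbf U=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix}.
\]
Let $\mathbf M(\lambda)$ be the transfer matrix of the first equation from $x_0$ to $x_0+2\pi$. It is entire of exponential type at most $2\pi$, and it belongs to $SU(2)$ for real $\lambda$. The discriminant $\mathcal D(\lambda)=\frac12\operatorname{tr}\mathbf M(\lambda)$ does not depend on $x_0$ or $\tau$. The mass $M=\int_\T|u|^2$ is also conserved.

\subsection{Upper bound}

\begin{prop}\label{prop:upper}
For every $\theta>0$ there is $L_0$ such that, if $L\ge L_0$, $v\in H^{10}$ and $\norm v_{C^2}\le L$, then
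\[
\sup_{\tau\ge0}\norm{S_\tau v}_{L^\infty}\le\frac M2+\theta L^2 .
\]
\end{prop}

\begin{proof}
Let $q(\lambda)=2\pi\lambda+M/(2\lambda)$, and note that $M\le2\pi L^2$.

\textbf{Step 1. Asymptotics of the monodromy matrix.}
Let $u$ be any potential of mass $M$ with $\norm u_{C^2}\le L$, where $L$ is large. We claim that, for $|\lambda|\ge L^{3/2}$,
\begin{equation}\label{eq:monodromy}
\mathbf M(\lambda)=\cos q\;\mathrm{Id}+\sin q\,\Big(-i\sigma_3+\frac{\mathbf U(x_0)}\lambda\Big)+O\big(L^3|\lambda|^{-2}e^{2\pi|\im\lambda|}\big).
\end{equation}
Set $\Psi=(\mathrm{Id}+\mathbf K)\tilde\Psi$, where
\[
\mathbf K=\frac{\sigma_3\mathbf U}{2i\lambda}+\frac{\mathbf U_x}{4\lambda^2}.
\]
Since $[-i\lambda\sigma_3,\mathbf K]=-\mathbf U+\sigma_3\mathbf U_x/(2i\lambda)$, the new equation is
\[
\tilde\Psi_x=\Big(-i\Big(\lambda+\frac{|u|^2}{2\lambda}\Big)\sigma_3+O(L^3|\lambda|^{-2})\Big)\tilde\Psi .
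\]
The diagonal part has a propagator of norm at most $e^{|\im\lambda||x-x'|}$. By Duhamel's formula, the transfer matrix of $\tilde\Psi$ is $e^{-iq\sigma_3}+O(L^3|\lambda|^{-2}e^{2\pi|\im\lambda|})$. Conjugating by $\mathrm{Id}+\mathbf K(x_0)$ gives \eqref{eq:monodromy}.

\textbf{Step 2. The off-diagonal entry.}
Fix $\tau$ and $x_0$. Let $\beta(\lambda)=\mathbf M_{12}(\lambda)$ for the potential $S_\tau v$, and let $u_*=S_\tau v(x_0)$. For real $\lambda$, the matrix $\mathbf M-\mathcal D\,\mathrm{Id}$ has operator norm $\sqrt{1-\mathcal D^2}$, and this quantity is conserved. It bounds $|\beta|$, and we can estimate it at time zero by \eqref{eq:monodromy}. Thus
\begin{equation}\label{eq:beta1}
|\beta(\lambda)|\le|\sin q(\lambda)|+CL^3\lambda^{-2}\qquad\text{for real }\lambda\text{ with }|\lambda|\ge L^{3/2}.
\end{equation}
Also $|\beta|\le1$ on $\R$, so the Phragm\'en--Lindel\"of theorem gives
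\begin{equation}\label{eq:beta2}
|\beta(\lambda)|\le e^{2\pi|\im\lambda|}\qquad\text{for all }\lambda\in\C.
\end{equation}
Finally, we apply \eqref{eq:monodromy} to $S_\tau v$, with $L$ replaced by a bound for its own $C^2$ norm. This gives
\begin{equation}\label{eq:beta3}
\frac{\lambda\,\beta(\lambda)}{\sin q(\lambda)}\longrightarrow u_*\qquad\text{as }\lambda\to i\infty .
\end{equation}

\textbf{Step 3. Removing the poles.}
For $|\lambda|>L^{3/2}$ we have
\[
\im q=\Big(2\pi-\frac{M}{2|\lambda|^2}\Big)\im\lambda,\qquad q'=2\pi+O(1/L).
\]
The zeros $\lambda_n$ of $\sin q$ in this region are therefore real and simple, with spacing $\frac12+O(1/L)$. By \eqref{eq:beta1}, the residue $r_n$ of $\beta/\sin q$ at $\lambda_n$ is $O(L^3\lambda_n^{-2})$. Hence $\sum_n|r_n|\lesssim L^{3/2}$, and the function
\[
g(\lambda)=\frac{\beta(\lambda)}{\sin q(\lambda)}-\sum_n\frac{r_n}{\lambda-\lambda_n}
\]
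is holomorphic for $|\lambda|>L^{3/2}$.

Suppose that $|\lambda|\ge L^{7/4}/2$ and that $\lambda$ is at distance at least $1/10$ from every $\lambda_n$. Splitting the sum at $|\lambda_n|=|\lambda|/2$, we get
\[
\sum_n\frac{|r_n|}{|\lambda-\lambda_n|}\lesssim\frac{L^{3/2}}{|\lambda|}+\frac{L^3\log|\lambda|}{|\lambda|^2}\lesssim L^{-1/4}.
\]
At such points we also have $|\sin q|\gtrsim e^{|\im q|}$. By \eqref{eq:beta2},
\begin{equation}\label{eq:g1}
|g(\lambda)|\le C\exp\Big(\frac M2\,\Big|\im\frac1\lambda\Big|\Big).
\end{equation}
The exponent is bounded on the omitted discs. By the maximum principle, \eqref{eq:g1} therefore holds for all $|\lambda|\ge L^{7/4}$, with a larger $C$.

In particular, $g$ is holomorphic at infinity. By \eqref{eq:beta3},
\begin{equation}\label{eq:g2}
\lim_{\lambda\to\infty}\lambda g(\lambda)=u_*-\sum_nr_n=u_*+O(L^{3/2}).
\end{equation}
Moreover, \eqref{eq:beta1} gives
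\begin{equation}\label{eq:g3}
|g(\lambda)|\le1+CL^{-1/4}\qquad\text{for real }\lambda\text{ with }|\lambda|\ge L^{7/4}\text{ and }|\sin q(\lambda)|=1 .
\end{equation}

\textbf{Step 4. Bernstein's inequality.}
Suppose that the proposition fails. Then there is a sequence of data, times and points along which
\[
L\to\infty,\qquad \frac{M}{2L^2}\to\kappa\in[0,\pi],\qquad |u_*|>\frac M2+\theta L^2 .
\]
The functions $f_L(\zeta)=g(L^2/\zeta)$ are holomorphic for $|\zeta|<L^{1/4}$. By \eqref{eq:g1} and Montel's theorem, a subsequence converges locally uniformly to an entire function $f$ with $|f(\zeta)|\le Ce^{\kappa|\im\zeta|}$.

Consecutive points in \eqref{eq:g3} are at distance less than $1$, so the corresponding values of $\zeta$ become dense in $\R$. Thus $|f|\le1$ on $\R$. Bernstein's inequality \cite[Chapter 11]{Boas} states that an entire function of exponential type at most $\kappa$ with this bound satisfies $|f'|\le\kappa$ on $\R$. However, \eqref{eq:g2} gives $|f'(0)|=\lim|u_*|/L^2\ge\kappa+\theta$, a contradiction.
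\end{proof}

\subsection{Lower bound}

\begin{prop}\label{prop:lower}
Let $\rho>1$. There are trigonometric polynomials $v^\tau$, $\tau>0$, such that
\[
\limsup_{\tau\to\infty}\norm{v^\tau}_\Hc^2\le\frac{\rho^2}{c_*^2},\qquad
\liminf_{\tau\to\infty}\norm{S_\tau v^\tau}_{L^\infty}\ge\pi\rho^2-\rho .
\]
\end{prop}

\begin{proof}
We recall the Darboux transformation \cite{MS}. Let $u$ solve \eqref{eq:nls}, let $\phi\ne0$ solve \eqref{eq:lax} at $\lambda=i\nu$ with $\nu>0$, and let $\Pi=\phi\phi^*/|\phi|^2$. Then $u+4\nu\Pi_{12}$ also solves \eqref{eq:nls}. The map
\begin{equation}\label{eq:darboux}
\Psi\longmapsto\Big(\mathrm{Id}-\frac{2i\nu}{\lambda+i\nu}\,\Pi\Big)\Psi
\end{equation}
sends solutions of \eqref{eq:lax} to solutions of the new Lax pair. It is invertible for $\lambda\ne\pm i\nu$.

\textbf{Step 1. The breather.}
We start from the plane wave $\rho e^{2i\rho^2\tau}$. Let $n$ be the largest integer smaller than $2\rho$. For $k=1,\dots,n$, set
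\[
\nu_k=\sqrt{\rho^2-k^2/4},\qquad
\mathbf B_k=\begin{pmatrix}\nu_k&\rho\\-\rho&-\nu_k\end{pmatrix},\qquad
\phi_k=e^{i\rho^2\tau\sigma_3}\,e^{(x+2i\nu_k\tau)\mathbf B_k}\begin{pmatrix}1\\1\end{pmatrix}.
\]
Then $\phi_k$ solves \eqref{eq:lax} at $\lambda=i\nu_k$. The real matrix $\mathbf B_k$ has eigenvalues $\pm ik/2$, so $(1,1)^T=p_k^++p_k^-$ with linearly independent eigenvectors $p_k^\pm$. Up to a nonzero scalar factor, $\phi_k$ equals
\[
e^{i\rho^2\tau\sigma_3}\big(p_k^++\zeta_kp_k^-\big),\qquad \zeta_k=e^{-ikx+2k\nu_k\tau}.
\]

We apply the Darboux transformation successively at $i\nu_1,\dots,i\nu_n$. At each step the remaining vectors are transformed by \eqref{eq:darboux}, and they stay nonzero because the $\nu_k$ are distinct. The construction is insensitive to scalar factors, and it commutes with conjugation by $e^{i\rho^2\tau\sigma_3}$. The resulting solution is therefore
\[
u(\tau,x)=e^{2i\rho^2\tau}\,\Phi(\zeta_1,\dots,\zeta_n),
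\]
where $\Phi$ is a smooth function on $\C^n$. It is $2\pi$-periodic in $x$, and it is bounded in $H^1$ for $\tau\le0$. Letting $\tau\to-\infty$ in \eqref{eq:nls} gives $\rho^2\Phi(0)=|\Phi(0)|^2\Phi(0)$, so $|\Phi(0)|\le\rho$.

At $(\tau,x)=(0,0)$, all the vectors are multiples of $(1,1)^T$, and they remain so after each step. Thus $\Pi_{12}=\frac12$ at each step. We recover the peak-height formula of \cite{CANB}:
\[
u(0,0)=\rho+\sum_{k=1}^n\sqrt{4\rho^2-k^2}\ \ge\ \int_0^{2\rho}\sqrt{4\rho^2-y^2}\,dy-\rho=\pi\rho^2-\rho .
\]

\textbf{Step 2. Data of small cost.}
The function $u(-\tau)$ need not belong to $\Hc$, so we approximate it. Let $\Phi_d$ be the Taylor polynomial of $\Phi$ at $0$ of degree $d$ in $(\zeta,\bar\zeta)$, and set
\[
\tilde v^\tau(x)=e^{-2i\rho^2\tau}\,\Phi_d\big(\zeta(-\tau,x)\big).
\]
This is a trigonometric polynomial of degree at most $nd$. With $\gamma=\min_k2k\nu_k>0$, we have
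\[
\norm{\tilde v^\tau-u(-\tau)}_{H^1}\lesssim_{\rho,d}e^{-(d+1)\gamma\tau}.
\]
Since $H^1$ is an algebra, the $H^1$ distance between $u$ and another solution grows at most like $e^{C_\rho t}$ over a time $t$ in $(-\infty,0]$, as long as this distance is at most $1$. We fix $d$ with $(d+1)\gamma>C_\rho$. Then $S_\tau\tilde v^\tau\to u(0)$ in $H^1$ as $\tau\to\infty$.

Choose $j_*$ with $c_{j_*}=c_*$, and let $v^\tau=e^{ij_*x}\tilde v^\tau$. By Galilean invariance, $\norm{S_\tau v^\tau}_{L^\infty}=\norm{S_\tau\tilde v^\tau}_{L^\infty}$. The polynomials $v^\tau$ have bounded degree. Their coefficient of index $j_*$ tends to $|\Phi(0)|$ in modulus, and all their other coefficients tend to zero. Hence $\norm{v^\tau}_\Hc^2\to|\Phi(0)|^2/c_*^2\le\rho^2/c_*^2$.
\end{proof}

\section{Asymptotics of the rate function}\label{sec:rate}

\subsection{Short times}

\begin{lem}\label{lem:short}
Uniformly for $f$ in bounded subsets of $H^{10}$, the datum $v=e^{-i\tau\pa_x^2}f$ satisfies
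\[
|S_\tau v(0)|^2=|f(0)|^2+4\tau^2\mathcal K(f)+O(\tau^3)\qquad\text{as }\tau\to0,
\]
where
\[
\mathcal K(f)=-\re\big(\bar f^{\,2}f_x^2+2|f|^2|f_x|^2+|f|^2f\bar f_{xx}\big)\big|_{x=0}.
\]
\end{lem}

\begin{proof}
Let $y(s)=e^{i(\tau-s)\pa_x^2}S_sv$, so that $y(0)=f$ and $y(\tau)=S_\tau v$. With $\mathcal Q(y)=|y|^2y$, equation \eqref{eq:nls} becomes
\[
y_s=2i\,e^{i(\tau-s)\pa_x^2}\mathcal Q\big(e^{-i(\tau-s)\pa_x^2}y\big).
\]
In particular $y=f+O(\tau)$ in $H^{10}$. Expanding the exponentials, we obtain in $H^1$
\[
y_s=2i|y|^2y-4(\tau-s)\big(\bar yy_x^2+2y|y_x|^2+y^2\bar y_{xx}\big)+O(\tau^2).
\]
The first term does not change $|y|$. Thus $\pa_s|y(s,0)|^2=8(\tau-s)\mathcal K(f)+O(\tau^2)$, and we integrate over $[0,\tau]$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:short}]
Let $k(x)=\sigma^{-2}\sum_jc_j^2e^{ijx}$. Then $k(0)=1$ and $\norm k_\Hc^2=\sigma^{-2}$. Computing $k'(0)$ and $k''(0)$ gives $\mathcal K(ak)=a^4\Delta^2$ for $a\ge0$. Moreover, $k$ is orthogonal in $\Hc$ to every function that vanishes at $0$, so
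\begin{equation}\label{eq:pyth}
\norm f_\Hc^2=\frac{|f(0)|^2}{\sigma^2}+\norm{f-f(0)k}_\Hc^2 .
\end{equation}
The linear Schr\"odinger flow preserves $\norm\cdot_\Hc$.

For the upper bound, take $f=ak$ with $a^2=z^2-4\Delta^2z^4\tau^2+C\tau^3$. If $C$ is large and $\tau$ is small, Lemma \ref{lem:short} gives $|S_\tau v(0)|\ge z$. Hence $I_\tau(z)\le a^2/\sigma^2$.

For the lower bound, let $v$ be a minimizer and $f=e^{i\tau\pa_x^2}v$. After a translation and a phase rotation, we may assume that $|S_\tau v(0)|\ge z$ and $f(0)\ge0$. The upper bound gives $\norm f_\Hc^2\le z^2/\sigma^2$ for small $\tau$, and Lemma \ref{lem:short} gives $f(0)^2\ge z^2-O(\tau^2)$. By \eqref{eq:pyth}, $f=zk+O(\tau)$ in $\Hc$. Therefore $\mathcal K(f)=z^4\Delta^2+O(\tau)$, and a second use of Lemma \ref{lem:short} gives
\[
\sigma^2I_\tau(z)\ge f(0)^2\ge z^2-4\Delta^2z^4\tau^2-O(\tau^3).\qedhere
\]
\end{proof}

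\subsection{Long times and large heights}

\begin{proof}[Proof of \eqref{eq:long}]
\textbf{Upper bound.}
For large $z$, choose $\rho$ with $\pi\rho^2-\rho=z+1$. Proposition \ref{prop:lower} gives
\begin{equation}\label{eq:upperI}
\limsup_{\tau\to\infty}I_\tau(z)\le\frac{\rho^2}{c_*^2}=\frac{z+O(\sqrt z)}{\pi c_*^2}.
\end{equation}

\textbf{Lower bound.}
Let $\tau\ge0$ be arbitrary. Suppose that $\norm{S_\tau v}_{L^\infty}\ge z$ and $\norm v_\Hc^2\le2z/(\pi c_*^2)$. Then $\norm v_{C^2}\le L$ with $L=C\sqrt z$. Proposition \ref{prop:upper} gives, as $z\to\infty$ and uniformly in $\tau$ and $v$,
\begin{equation}\label{eq:lowerI}
z-o(z)\le\frac M2=\pi\sum_j|v_j|^2\le\pi c_*^2\norm v_\Hc^2 .
\end{equation}
Hence $\inf_\tau I_\tau(z)\ge(1-o(1))\,z/(\pi c_*^2)$. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mechanism}(ii)]
Let $z$ be large. By \eqref{eq:upperI}, every minimizer $v$ of \eqref{eq:rate} satisfies
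\[
\norm v_\Hc^2\le\frac{z+O(\sqrt z)}{\pi c_*^2}
\]
once $\tau$ is large enough in terms of $z$. By \eqref{eq:lowerI},
\[
\sum_j|v_j|^2=\frac z\pi+o(z),\qquad \sum_j\Big(\frac1{c_j^2}-\frac1{c_*^2}\Big)|v_j|^2=o(z).
\]
Since $\max_{j\ne j_*}c_j<c_*$, we have $c_j^{-2}-c_*^{-2}\gtrsim c_j^{-2}$ for $j\ne j_*$. By the Cauchy--Schwarz inequality,
\[
\sum_{j\ne j_*}|v_j|\le\sigma\Big(\sum_{j\ne j_*}\frac{|v_j|^2}{c_j^2}\Big)^{1/2}=o(\sqrt z).
\]
It follows that $|v_{j_*}|=\sqrt{z/\pi}+o(\sqrt z)$. For large $z$, all minimizers thus satisfy the claimed inequality with $\theta/2$ in place of $\theta$. The left-hand side of that inequality is Lipschitz on $H^{10}$, so the result follows from part (i).
\end{proof}

\end{document}
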